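\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\HH{{\mathbb H}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,{\mathrm d}}
\newcommand\ii{{\mathrm i}}
\newcommand\grM{{\mathfrak M}}
\newcommand\grN{{\mathfrak N}}
\newcommand\grS{{\mathfrak S}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Two squares, two cubes and two sixth powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11F30}
\keywords{Waring's problem, convexity barrier, differencing, theta function}

\begin{abstract}
Every large natural number is the sum of two squares, two cubes and two sixth powers of natural numbers, and the number of representations obeys the asymptotic formula of Hardy and Littlewood. Even the existence of a representation was previously known only under the generalised Riemann hypothesis. The method also shows that the numbers $x^2+y^3+z^6$ have positive lower density.
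\end{abstract}

\maketitle

\section{Introduction}

Let $R(n)$ denote the number of solutions in natural numbers of the equation
\begin{equation}\label{11}
x_1^2+x_2^2+y_1^3+y_2^3+z_1^6+z_2^6=n.
\end{equation}
The reciprocals of the six exponents add up to $2$, so this instance of Waring's problem lies exactly on the convexity barrier of the circle method. To describe what is expected, write
$$ S_k(q,a)=\sum_{x=1}^q e(ax^k/q),\qquad A(q,a)=q^{-3}S_2(q,a)S_3(q,a)S_6(q,a), $$
and put
$$ \gamma=\Gamma(\tfrac32)\Gamma(\tfrac43)\Gamma(\tfrac76)=0.734\ldots,\qquad
\grS(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q A(q,a)^2e(-an/q). $$
The series converges absolutely, and $1\ll\grS(n)\ll1$ for all $n$ (see \cite[Section 2]{W14}). The anticipated formula is $R(n)\sim\gamma^2\grS(n)n$.

It is easy to see where the classical approach fails. For large $N$, let
\begin{equation}\label{12}
w_k(x)=\exp(-2\pi x^k/N),\qquad f_k(\alpha)=\sum_{x=1}^\infty w_k(x)e(\alpha x^k),\qquad f=f_2f_3f_6 .
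\end{equation}
Then
\begin{equation}\label{13}
R(n)\exp(-2\pi n/N)=\int_0^1 f(\alpha)^2e(-\alpha n)\dd\alpha,
\end{equation}
and with $N=n$ one needs the minor arcs to contribute $o(N)$. The integral of $|f|^2$ is a weighted count of the solutions of
$$ x_1^2-x_2^2=y_2^3-y_1^3+z_2^6-z_1^6, $$
and divisor function estimates bound it by $O(N^{1+\eps})$. The diagonal solutions alone contribute $\gg N$. There are therefore two obstacles. The factor $N^\eps$ has to be removed altogether, and after that one must still find cancellation in \eqref{13}.

Hooley \cite{H81a} obtained the asymptotic formula when a further power is added to \eqref{11}, and the methods of Vaughan \cite{V80} apply when one sixth power is replaced by a fifth power. Either change takes the problem off the barrier. For two squares and three cubes, which is on the barrier, Hooley \cite{H81b} established the asymptotic formula. As for \eqref{11} itself, Wooley \cite{W13} used a method of Golubeva to prove solubility for large $n$ under the generalised Riemann hypothesis. That argument produces solutions of a special kind and gives no asymptotic formula. Unconditionally, Wooley \cite{W14} showed that the formula fails for at most $O((\log X)^{3+\eps})$ numbers $n\le X$, and L\"u and Mu \cite{LM} lowered the exponent to $2+\eps$. We remove the exceptional set.

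\begin{thm}\label{thmA}
As $n\to\infty$, one has $R(n)=\gamma^2\grS(n)n+o(n)$. In particular, every sufficiently large natural number is the sum of two squares, two cubes and two sixth powers of natural numbers.
\end{thm}

There is a ternary companion to this problem. Let $r(n)$ be the number of solutions of $x^2+y^3+z^6=n$ in natural numbers. Almost all numbers are sums of a square, a cube and a fifth power \cite{V80}. With a sixth power this is false, because $r(n)$ has mean value $\gamma<1$, and the question is whether a positive proportion is represented. Lower bounds in such problems have been derived from the mean value of the Erd\H os--Hooley $\Delta$-function by Robert \cite{R}, by Koukoulopoulos and Tao \cite{KT}, and by de la Bret\`eche and Tenenbaum \cite{BT}. The strongest of these miss positive density by a power of $\log\log X$. Let
$$ \grS^*=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^q|A(q,a)|^2 . $$

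\begin{thm}\label{thmB}
As $X\to\infty$, one has
$$ \sum_{n\le X}r(n)^2\sim(\gamma+\gamma^2\grS^*)X. $$
The natural numbers of the form $x^2+y^3+z^6$ have lower density at least $\gamma/(1+\gamma\grS^*)$.
\end{thm}

We deal with the two obstacles separately. The first comes from the arcs on which $f_2$ is much larger than $N^{1/4}$. After pruning and Cauchy's inequality, it is enough to know that the fourth moment of the cubic sum cannot concentrate on a small set. This is the content of the next theorem, in which the coefficients are arbitrary and no power of $\log P$ is lost.

\begin{thm}\label{thmC}
Let $16\le T\le P$, and let $g(\alpha)=\sum_{1\le y\le P}c(y)e(\alpha y^3)$ with $|c(y)|\le1$. If $E\subset[0,1]$ has measure at most $1/T$, then
$$ \int_E|g(\alpha)|^4\dd\alpha\ll P^2\Big(\frac{\log\log T}{\log T}\Big)^2 . $$
The implicit constant is absolute.
\end{thm}

The version that we apply follows at once. Take $P=N^{1/3}$ and cut $f_3$ into the blocks $(j-1)P<y\le jP$. On the $j$-th block one has $w_3(y)\le\exp(-(j-1)^3)$. We use Theorem \ref{thmC} with $jP$ in place of $P$ and sum over $j$ by Minkowski's inequality. For $T$ and $E$ as in the theorem, this gives
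\begin{equation}\label{14}
\int_E|f_3(\alpha)|^4\dd\alpha\ll P^2\Big(\frac{\log\log T}{\log T}\Big)^2 .
\end{equation}

Theorem \ref{thmC} is proved by differencing modulo $p^3$, with primes $p$ chosen in terms of $T$. Sorting the variable by a prime factor from a prescribed range, and differencing modulo its cube, goes back to Vaughan's work on eight cubes \cite{V86}. Pairs of multiples of $p$ would spoil the differenced sum and must be removed first; pairs with a common factor are likewise removed from a differenced cubic sum by Br\"udern and Rydin Myerson \cite{BM}. A related treatment of large values on the fibres of $\alpha\mapsto p^k\alpha$ is used for high moments by Davidson \cite{Da}, who builds on work of Chow and Dietmann.

For the second obstacle we count prime factors. A prime $p\equiv1\bmod3$ divides a sum of two cubes with probability about $3/p$. We show that the Fourier coefficients of the rest of the integrand, suitably truncated, carry their mean square on numbers that such primes divide with probability about $1/p$. The two sequences are then almost orthogonal. Separating two sets by their normal number of prime factors is an idea familiar from Erd\H os's work on the multiplication table, and our use of Cauchy's inequality is a form of Linnik's dispersion method. The dispersion is evaluated by spectral theory. Any exponent below $\frac16$ towards the Ramanujan--Selberg conjecture would suffice here, and we use the exponent $\frac7{64}$ of Kim and Sarnak \cite{KS}. As presented, the argument gives no rate of convergence in Theorems \ref{thmA} and \ref{thmB}.

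Theorem \ref{thmC} is proved in Section 2. Section 3 treats the major arcs, Section 4 the first obstacle, and Sections 5 and 6 the second. The pieces are assembled in Section 7.

We write $e(\alpha)=\exp(2\pi\ii\alpha)$ and $\widehat G(m)=\int_0^1G(\alpha)e(-\alpha m)\dd\alpha$. Norms $\|\cdot\|_s$ and integrals without limits refer to $[0,1]$, which we identify with $\RR/\ZZ$. The letter $p$ denotes a prime, and $d(m)$ is the number of divisors of $m$. Estimates involving $\eps$ hold for each $\eps>0$, with constants that may depend on it. Except in the proof of Theorem \ref{thmC}, we have $P=N^{1/3}$ and $Z=N^{1/6}$, and $o(\cdot)$ refers to $N\to\infty$.

\section{The cubic Weyl sum}

We rely on the paucity of non-trivial solutions of $x_1^k+x_2^k=x_3^k+x_4^k$. Hooley obtained the following bound with exponent $\frac53+\eps$; see \cite{H80} for $k=3$ and \cite{H96} for $k=6$.

\begin{lemma}\label{L21}
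Let $k=3$ or $6$. The equation $x_1^k+x_2^k=x_3^k+x_4^k$ has $O(B^{7/4})$ solutions with $1\le x_i\le B$ and $\{x_1,x_2\}\ne\{x_3,x_4\}$.
\end{lemma}

Hence, if $u(\alpha)=\sum c(y)e(\alpha y^3)$ runs over $Y$ natural numbers not exceeding $B$, and $|c(y)|\le 1$, then
\begin{equation}\label{21}
\|u\|_4^4\le2Y^2+O(B^{7/4}).
\end{equation}
In particular $\|g\|_4^4\ll P^2$, so in proving Theorem \ref{thmC} we may suppose that $T$ is large. Put
$$ Y_0=(\log T)^8,\qquad Y_1=T^{1/16}. $$
Until that proof is complete, $p$ is a prime in $(Y_0,Y_1]$. Let $g_p$ be the part of the sum $g$ where $p\mid y$, and let $g_p^*=g-g_p$. Let $u_p$ be the part where $p$ is the least prime factor of $y$ in $(Y_0,Y_1]$, and let $u_0$ be the part where $y$ has no prime factor in this interval. Then
\begin{equation}\label{22}
g=u_0+\sum_pu_p .
\end{equation}
Both $g_p$ and $u_p$ are cubic sums of length $P/p$ in the variable $p^3\alpha$. Thus \eqref{21} gives
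\begin{equation}\label{23}
\|g_p\|_4^4\ll (P/p)^2,\qquad \|u_p\|_4^4\ll (P/p)^2,\qquad \|g_p^*\|_4^4\ll P^2 .
\end{equation}
By an upper bound sieve, $u_0$ has $O(P\log Y_0/\log Y_1)$ terms. Since $T\le P$, we see from \eqref{21} that
\begin{equation}\label{24}
\|u_0\|_4^4\ll P^2(\log\log T/\log T)^2 .
\end{equation}

\begin{lemma}\label{L22}
With $E$ as in Theorem \ref{thmC}, one has
$$ \int_E|g_p^*u_p|^2\dd\alpha\ll P^2(T^{-1/4}+p^{-5/2}). $$
\end{lemma}

\begin{proof}
The part of $E$ where $|u_p|^2\le T^{1/4}P$ contributes at most
$$ T^{1/4}P\int_E|g_p^*|^2\dd\alpha\le T^{-1/4}P\|g_p^*\|_4^2\ll P^2T^{-1/4}. $$
Let $V=|u_p|^2$ where $|u_p|^2>T^{1/4}P$, and let $V=0$ elsewhere. It remains to bound $\int V|g_p^*|^2\dd\alpha$. By \eqref{23},
$$ \int V\dd\alpha\le (T^{1/4}P)^{-1}\|u_p\|_4^4\ll PT^{-1/4},\qquad \|V\|_2\ll P/p . $$
The function $V$ has period $p^{-3}$, so only the frequencies of $|g_p^*|^2$ that are divisible by $p^3$ affect the integral. Therefore
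$$ \int V|g_p^*|^2\dd\alpha\le P\int V\dd\alpha+\|V\|_2\|D_p\|_2, $$
where
$$ D_p(\alpha)=\sum_{\substack{y_1\ne y_2,\ p\,\nmid\, y_1y_2\\ y_1^3\equiv y_2^3\bmod p^3}}c(y_1)\overline{c(y_2)}\,e(\alpha(y_1^3-y_2^3)) $$
and $1\le y_1,y_2\le P$. As $p\nmid 3y_2$, the congruence confines $y_1$ to at most three classes modulo $p^3$. Also $p^3\le P^{3/16}$, so $D_p$ has $O(P^2p^{-3})$ terms. Two distinct terms with the same frequency give a solution counted in Lemma \ref{L21}. Consequently
$$ \|D_p\|_2^2\ll P^2p^{-3}+P^{7/4}\ll P^2p^{-3}, $$
and the lemma follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thmC}]
At each point, either $|g|\le2|g_p^*|$ or $|g|\le2|g_p|$. Hence $|g|^3\le2|g|^2|g_p^*|+8|g_p|^3$. By H\"older's inequality, \eqref{23} and Lemma \ref{L22},
\begin{align*}
\int_E|g|^3|u_p|\dd\alpha&\ll\|g\|_4^2\Big(\int_E|g_p^*u_p|^2\dd\alpha\Big)^{1/2}+\|g_p\|_4^3\|u_p\|_4\\
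&\ll P^2(T^{-1/8}+p^{-5/4}).
\end{align*}
The sum of this over $p$ is $\ll P^2(Y_1T^{-1/8}+Y_0^{-1/4})\ll P^2(\log T)^{-2}$. Now use \eqref{22} for one of the four factors in $|g|^4$, and note that $|g|^3|u_0|\le\frac34|g|^4+\frac14|u_0|^4$. We obtain
$$ \int_E|g|^4\dd\alpha\le\frac34\int_E|g|^4\dd\alpha+\frac14\|u_0\|_4^4+O\big(P^2(\log T)^{-2}\big). $$
The theorem follows from \eqref{24}.
\end{proof}

We record one more consequence of Lemma \ref{L21}. Let
$$ \sigma_k=\sum_{x=1}^\infty w_k(x)^2\sim\Gamma(1+1/k)(N/4\pi)^{1/k}. $$
For $k=3$ or $6$, define $a_k^\pm(0)=0$ and
$$ a_k^\pm(m)=\sum_{x^k\pm y^k=m}w_k(x)w_k(y)\quad(m\ne0),\qquad F_k^\pm(\alpha)=\sum_ma_k^\pm(m)e(\alpha m). $$
Then $f_k^2=F_k^+$ and $|f_k|^2=\sigma_k+F_k^-$. When a modulus $\ell$ is given, $\xi_k^\pm$ denotes the random residue class $x^k\pm y^k$, with $x$ and $y$ independent and uniformly distributed modulo $\ell$. We use $\EE$ and $\PP$ for expectation and probability, and put $\nu^+=2$, $\nu^-=1$.

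\begin{lemma}\label{L23}
Let $k=3$ or $6$, and let $\eta$ be a fixed function on $\ZZ$ with period $\ell$. Then
$$ \sum_m\eta(m)a_k^\pm(m)^2=\nu^\pm\sigma_k^2\big(\EE\,\eta(\xi_k^\pm)+o(1)\big). $$
\end{lemma}

\begin{proof}
The left hand side is a weighted sum over the solutions of $x_1^k\pm y_1^k=x_2^k\pm y_2^k\ne0$. Terms in which a variable exceeds $N^{1/k}\log N$ contribute $O(1)$. By Lemma \ref{L21}, the non-trivial solutions then contribute $o(\sigma_k^2)$. A pair $(x_1,y_1)$ with $x_1\ne y_1$ belongs to exactly $\nu^\pm$ trivial solutions, and the pairs with $x_1=y_1$ contribute $O(\sigma_k)$. Finally, the sum of $w_k(x)^2$ over a class modulo $\ell$ is $\sigma_k/\ell+O(1)$.
\end{proof}

In particular,
\begin{equation}\label{25}
\|f_3\|_4^4\ll P^2,\qquad\|f_6\|_4^4\ll Z^2,\qquad \|f_3f_6\|_2^2\ll PZ=N^{1/2}.
\end{equation}

\section{Major arcs}

For $1\le Q\le N^{1/2}$, let $\grM(Q)$ be the set of $\alpha\in\RR/\ZZ$ for which there are coprime integers $a,q$ with $1\le q\le Q$ and $|q\alpha-a|\le Q/N$. Its measure is at most $2Q^2/N$. Our major arcs are $\grM(W)$, where $W=N^{1/100}$.

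\begin{lemma}\label{L31}
The series $\grS^*$ converges. Uniformly for $n\ge1$, one has
\begin{align*}
\int_{\grM(W)}f(\alpha)^2e(-\alpha n)\dd\alpha&=\gamma^2\grS(n)\,n\exp(-2\pi n/N)+o(N),\\
\int_{\grM(W)}|f(\alpha)|^2\dd\alpha&=\gamma^2\grS^*\frac N{4\pi}+o(N).
\end{align*}
\end{lemma}

\begin{proof}
For $(a,q)=1$ one has $S_k(q,a)\ll q^{1-1/k}$, and $S_k(q,a)\ll q^{1/2}$ if $q$ is prime \cite[Theorem 4.2 and Lemma 4.3]{hlm}. The inner sum in $\grS^*$ is multiplicative in $q$. It is $O(p^{-2})$ at $q=p$ and $O(p^{-l})$ at $q=p^l$, so the series converges.

Let $\alpha=a/q+\beta$ with $q\le W$ and $q|\beta|\le W/N$, and put $s=2\pi(N^{-1}-\ii\beta)$. The function $\exp(-sx^k)$ has total variation $O(1+N|\beta|)$ on $[0,\infty)$. Comparing the sum over each class modulo $q$ with an integral, we find that
$$ f_k(\alpha)=q^{-1}S_k(q,a)\Gamma(1+1/k)s^{-1/k}+O(W). $$
Thus $f(\alpha)=\gamma A(q,a)s^{-1}+O(NW/Z)$. The arcs in $\grM(W)$ are disjoint, and the error term contributes $O(NW^3/Z)=o(N)$ to either integral.

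Extending the integration over $\beta$ to $\RR$ changes the term belonging to $a/q$ by $O(N|A(q,a)|^2q/W)$. Because $\grS^*$ converges, these errors sum to $o(N)$, and the sum over $q$ may be completed at the same cost. It remains to note that
$$ \int_\RR s^{-2}e(-\beta n)\dd\beta=n\exp(-2\pi n/N),\qquad\int_\RR|s|^{-2}\dd\beta=\frac N{4\pi}. \qedhere $$
\end{proof}

\section{Minor arcs: pruning}

For $\tau$ in the upper half plane $\HH$, let
$$ \Theta(\tau)=\sum_{x\in\ZZ}e(x^2\tau),\qquad\hgt(\tau)=\max_{g\in\mathrm{SL}_2(\ZZ)}\Ima g\tau . $$
The function $\Theta^2$ is a modular form of weight $1$ for $\Gamma_1(4)$. Its finitely many translates under $\mathrm{SL}_2(\ZZ)$ are bounded on the standard fundamental domain, and so
\begin{equation}\label{41}
(\Ima\tau)\,|\Theta(\tau)|^4\ll\hgt(\tau).
\end{equation}
When $\tau=\alpha+\ii/N$ we have $\Theta(\tau)=1+2f_2(\alpha)$, and $\hgt(\tau)$ is the maximum of $N/(q^2+N^2(q\alpha-a)^2)$ over coprime pairs $a,q$. Hence, for $1\le Q\le N^{1/2}$,
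\begin{equation}\label{42}
\hgt(\alpha+\ii/N)\ge\frac N{2Q^2}\quad(\alpha\in\grM(Q)),\qquad
\hgt(\alpha+\ii/N)<\frac N{Q^2}\quad(\alpha\notin\grM(Q)).
\end{equation}
Together with \eqref{41}, this recovers the familiar bound
\begin{equation}\label{43}
|f_2(\alpha)|^2\ll N/Q\qquad(\alpha\notin\grM(Q)).
\end{equation}

The next lemma is a simple case of Br\"udern's pruning lemma \cite[Lemma 2]{B88}. It matters that the first term in each bound is free of $\eps$.

\begin{lemma}\label{L41}
For $1\le Q\le N^{1/2}$, one has
$$ \int_{\grM(Q)}|f_3|^2\dd\alpha\ll\frac QN(QP+P^{2+\eps}),\qquad
\int_{\grM(Q)}|f_6|^4\dd\alpha\ll\frac QN(QZ^2+Z^{4+\eps}). $$
\end{lemma}

\begin{proof}
Let $\Lambda$ be $|f_3|^2$ or $|f_6|^4$. Since $\Lambda\ge0$, we may drop the condition $(a,q)=1$. By orthogonality,
\begin{align*}
\int_{\grM(Q)}\Lambda\dd\alpha&\le\sum_{q\le Q}\sum_{a=1}^q\int_{|\beta|\le Q/(qN)}\Lambda\Big(\frac aq+\beta\Big)\dd\beta
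\le\frac{2Q}N\sum_{q\le Q}\sum_{q\mid m}|\widehat\Lambda(m)|\\
&\le\frac{2Q}N\Big(Q\widehat\Lambda(0)+\sum_{m\ne0}d(|m|)|\widehat\Lambda(m)|\Big).
\end{align*}
The last sum is $O(N^\eps\Lambda(0))$. In the first case $\widehat\Lambda(0)=\sigma_3$, and in the second $\widehat\Lambda(0)\ll Z^2$ by \eqref{25}.
\end{proof}

From now on, $K=2^{J_0}$ with an integer $J_0\ge4$. We keep $K$ fixed while $N\to\infty$.

\begin{lemma}\label{L42}
When $N$ is large in terms of $K$, one has
$$ \int_{\grM(N^{1/2}/K)\setminus\grM(W)}|f(\alpha)|^2\dd\alpha\ll N(\log K)^{-1/3}, $$
with an absolute implicit constant.
\end{lemma}

\begin{proof}
Let $Q_j=2^{-j}N^{1/2}$. The domain of integration is the disjoint union of the sets
$$ \grN_j=\grM(Q_j)\setminus\big(\grM(Q_{j+1})\cup\grM(W)\big) $$
with $j\ge J_0$ and $Q_j>W$. By \eqref{43}, we have $|f_2|^2\ll N/Q_j$ on $\grN_j$.

First suppose that $Q_j\le N^{1/3+1/2000}$. If $\alpha\notin\grM(W)$, then Dirichlet's theorem supplies coprime $a,q$ with $W<q\le N/W$ and $|q\alpha-a|\le W/N$. Weyl's inequality \cite[Lemma 2.4]{hlm} and partial summation give $f_6(\alpha)\ll Z^{1+\eps}W^{-1/32}$. By the first bound in Lemma \ref{L41},
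$$ \int_{\grN_j}|f|^2\dd\alpha\ll(Q_jP+P^2)Z^2N^{\eps-1/1600}\ll N^{1-1/8000+\eps}. $$
These values of $j$ contribute $o(N)$ in total.

For the remaining $j$, the second bound in Lemma \ref{L41} reads $\int_{\grM(Q_j)}|f_6|^4\dd\alpha\ll Q_j^2Z^2/N$. Cauchy's inequality now gives
\begin{equation}\label{44}
\int_{\grN_j}|f|^2\dd\alpha\ll N^{1/2}Z\Big(\int_{\grN_j}|f_3|^4\dd\alpha\Big)^{1/2}.
\end{equation}
We group these $j$ into blocks $J\le j<2J$, where $J=J_0,2J_0,4J_0,\dots$. For a non-empty block one has $16\le2^J\le N^{1/6}\le P$. Its sets $\grN_j$ are disjoint and lie in $\grM(Q_J)$, which has measure at most $2^{-J}$. We sum \eqref{44} over the block, use Cauchy's inequality, and apply \eqref{14} with $T=2^J$. The result is
$$ \ll N^{1/2}Z\,J^{1/2}\Big(\int_{\grM(Q_J)}|f_3|^4\dd\alpha\Big)^{1/2}\ll N^{1/2}ZP\,\frac{\log J}{J^{1/2}}\ll NJ^{-1/3}. $$
Summation over the blocks completes the proof.
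\end{proof}

\section{Minor arcs: the theta function}

Fix a smooth function $\chi_0:(0,\infty)\to[0,1]$ that equals $1$ on $(0,1]$ and $0$ on $[2,\infty)$. Put $\chi(\tau)=\chi_0(K^{-2}\hgt(\tau))$. This function is invariant under $\mathrm{SL}_2(\ZZ)$ and has compact support modulo this group. It is smooth, because $\hgt$ is smooth where it exceeds $1$. Inside integrals over $\alpha$, the functions $\chi$ and $\Theta$ are evaluated at $\tau=\alpha+\ii/N$. By \eqref{42}, when $N$ is large,
\begin{equation}\label{51}
\chi=1\ \text{ off }\ \grM(N^{1/2}/K),\qquad\chi=0\ \text{ on }\ \grM(W).
\end{equation}

Define
$$ \Phi^+(\tau)=(\Ima\tau)^{1/2}\chi(\tau)\Theta(\tau)^2,\qquad\Phi^-(\tau)=|\Phi^+(\tau)|, $$
and
$$ \mu_N=\int_0^1\Phi^-(\alpha+\ii/N)\dd\alpha,\quad
\Psi^+(\alpha)=\Phi^+(\alpha+\ii/N),\quad\Psi^-(\alpha)=\Phi^-(\alpha+\ii/N)-\mu_N . $$
The function $\Phi^-=(\Ima\tau)^{1/2}\chi|\Theta|^2$ is smooth and $\Gamma_0(4)$-invariant. By \eqref{41}, all of $\Phi^\pm$, $\mu_N$ and $\Psi^\pm$ are $O(K)$. In this section and the next, implicit constants may depend on $K$.

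Our first lemma is a standard application of spectral theory; compare \cite{MS} and \cite[Section 3]{SU}. We include the argument because uniformity in $m$ is essential.

\begin{lemma}\label{L51}
Let $\Phi$ be a smooth function on $\HH$ that is invariant under $\Gamma_1(M)$ and has compact support modulo this group. Then, uniformly for integers $m\ne0$ and for $N\ge1$,
$$ \int_0^1\Phi(\alpha+\ii/N)e(-\alpha m)\dd\alpha\ll_\Phi N^{-3/8}. $$
\end{lemma}

\begin{proof}
Expand $\Phi$ in terms of the constant function, an orthonormal basis of Maass cusp forms, and the Eisenstein series on the critical line \cite[Theorem 7.3]{Iw}. For congruence groups there is no other spectrum. If $u$ is one of the cusp forms or Eisenstein series, with eigenvalue $\frac14+t^2$, then
$$ \int_0^1u(\alpha+\ii/N)e(-\alpha m)\dd\alpha=\rho_u(m)N^{-1/2}K_{\ii t}(2\pi|m|/N), $$
where $K_{\ii t}$ is the Bessel function. The basis can be chosen so that
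\begin{equation}\label{52}
|\Ima t|\le\tfrac7{64},\qquad\rho_u(m)\ll_M(1+|t|)\exp(\pi|t|/2)\,|m|^{1/8}.
\end{equation}
Indeed, take each cusp form $u$ in the span of the functions $u_0(b\tau)$ with $b\mid M$, for some newform $u_0$. Kim and Sarnak \cite{KS} show that $|\Ima t|\le\frac7{64}$, and that the Hecke eigenvalues of $u_0$ satisfy $|\lambda(m)|\le d(m)m^{7/64}$. It follows that $\rho_u(m)\ll_M|m|^{1/8}\max_{b\mid M}|\rho_u(b)|$, and the maximum is bounded as required by \cite[Theorem 3.2]{Iw}. For Eisenstein series, $\rho_u(m)$ is a linear combination of twisted divisor sums, divided by $\Gamma(\frac12+\ii t)$ and by values $L(1+2\ii t,\psi)$ of Dirichlet $L$-functions to moduli dividing $M$. Here \eqref{52} follows from $1/L(1+2\ii t,\psi)\ll_M\log(2+|t|)$.

Next, apply Stirling's formula in the integral
$$ K_{\ii t}(x)=\frac1{8\pi\ii}\int_{\mathrm{Re}\,s=1/8}\Gamma\Big(\frac{s+\ii t}2\Big)\Gamma\Big(\frac{s-\ii t}2\Big)\Big(\frac x2\Big)^{-s}\dd s . $$
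This gives $K_{\ii t}(x)\ll(1+|t|)\exp(-\pi|t|/2)x^{-1/8}$ for all $x>0$. The $m$-th coefficient of $u$ at height $1/N$ is therefore $O((1+|t|)^2N^{-3/8})$. All powers of the Laplacian applied to $\Phi$ are square integrable, and the number of cusp forms with $|t|\le B$ is $O_M(B^2)$ for $B\ge1$. By Parseval's identity and Cauchy's inequality, the spectral expansion of $\Phi$ converges absolutely with the extra weight $(1+|t|)^2$. The lemma follows.
\end{proof}

We can now describe how the Fourier coefficients of $G^\pm=\Psi^\pm F_6^\pm$ are distributed among residue classes.

\begin{lemma}\label{L52}
Let $\eta$ be a fixed function on $\ZZ$ with period $\ell$. Then
$$ \sum_m\eta(m)|\widehat{G^\pm}(m)|^2=\nu^\pm\sigma_6^2\sum_h|\widehat{\Psi^\pm}(h)|^2\,\EE\,\eta(h+\xi_6^\pm)+o(Z^2). $$
\end{lemma}

\begin{proof}
We omit the sign where possible. By linearity we may take $\eta(m)=e(\beta m)$, where $\beta=c/\ell$ and $c\in\ZZ$. The left hand side is then
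$$ \int_0^1G(\alpha+\beta)\overline{G(\alpha)}\dd\alpha=\sum_m\widehat\Omega(m)\widehat U(-m), $$
where $\Omega(\alpha)=\Psi(\alpha+\beta)\overline{\Psi(\alpha)}$ and $U(\alpha)=F_6(\alpha+\beta)\overline{F_6(\alpha)}$. The term $m=0$ is
$$ \Big(\sum_h|\widehat\Psi(h)|^2e(\beta h)\Big)\Big(\sum_ja_6(j)^2e(\beta j)\Big). $$
By Lemma \ref{L23} and the boundedness of $\Psi$, this is the asserted main term up to $o(Z^2)$.

For the other terms, let $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma_1(4\ell^2)$. Then
$$ \begin{pmatrix}1&\beta\\0&1\end{pmatrix}\begin{pmatrix}A&B\\C&D\end{pmatrix}\begin{pmatrix}1&-\beta\\0&1\end{pmatrix}
=\begin{pmatrix}A+C\beta&B+(D-A)\beta-C\beta^2\\C&D-C\beta\end{pmatrix}\in\Gamma_1(4). $$
Hence, under $\Gamma_1(4\ell^2)$, the functions $\Theta(\tau+\beta)^2$ and $\Theta(\tau)^2$ have the same factor of automorphy $C\tau+D$, and $\chi(\tau+\beta)$ is invariant. Lemma \ref{L51} therefore applies, with $M=4\ell^2$, to each of
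$$ \Phi^+(\tau+\beta)\overline{\Phi^+(\tau)},\qquad\Phi^-(\tau+\beta)\Phi^-(\tau),\qquad\Phi^-(\tau+\beta),\qquad\Phi^-(\tau). $$
Since $\mu_N$ is bounded, we obtain $\widehat\Omega(m)\ll_\ell N^{-3/8}$ for $m\ne0$, with either sign. Moreover $\sum_m|\widehat U(m)|\le f_6(0)^4\ll Z^4$. The terms with $m\ne0$ thus contribute $O_\ell(Z^4N^{-3/8})=O_\ell(Z^2N^{-1/24})$.
\end{proof}

The last lemma of this section is needed only for Theorem \ref{thmB}.

\begin{lemma}\label{L53}
For odd primes $p$, one has
$$ \limsup_{N\to\infty}\sum_{h\equiv0\bmod p}|\widehat{\Psi^-}(h)|^2\ll p^{-3/4}. $$
\end{lemma}

\begin{proof}
Let $\Phi_0$ be $\Phi^-$ minus its mean over $\Gamma_0(4)\backslash\HH$, and consider the Hecke operator
$$ \mathrm T_p\Phi_0(\tau)=\frac1p\Phi_0(p\tau)+\frac1p\sum_{b=1}^p\Phi_0\Big(\frac{\tau+b}p\Big). $$
By \cite{KS}, its norm on the functions of mean zero in $L^2(\Gamma_0(4)\backslash\HH)$ is at most $2p^{7/64-1/2}\ll p^{-3/8}$. Now $\widehat{\Psi^-}(0)=0$, and $\Psi^-(\alpha)$ differs from $\Phi_0(\alpha+\ii/N)$ by a constant. The sum in question is therefore at most
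$$ \int_0^1\Big|\frac1p\sum_{b=1}^p\Phi_0\Big(\alpha+\frac bp+\frac\ii N\Big)\Big|^2\dd\alpha
\ll\int_0^1|\mathrm T_p\Phi_0(\alpha+\ii p/N)|^2\dd\alpha+p^{-2}. $$
By Sarnak's theorem \cite{Sa}, the average of a bounded continuous function on $\Gamma_0(4)\backslash\HH$ along the closed horocycle of height $v$ tends to its mean as $v\to0$. Hence the last integral tends to the mean of $|\mathrm T_p\Phi_0|^2$, which is $O(p^{-3/4})$.
\end{proof}

\section{Minor arcs: counting prime factors}

We come to the source of the cancellation.

\begin{lemma}\label{L61}
For fixed $K$, and uniformly in the integer $n$, one has
$$ \int_0^1\Psi^+F_3^+F_6^+e(-\alpha n)\dd\alpha=o(PZ),\qquad\int_0^1\Psi^-F_3^-F_6^-\dd\alpha=o(PZ). $$
\end{lemma}

\begin{proof}
We treat both integrals together, taking $n=0$ for the lower sign. In either case the integral equals
\begin{equation}\label{61}
\sum_ma_3(m)\widehat G(n-m).
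\end{equation}
By Lemma \ref{L23} and the boundedness of $\Psi$, we have
\begin{equation}\label{62}
\sum_ma_3(m)^2\ll P^2,\qquad\sum_m|\widehat G(m)|^2\ll Z^2 .
\end{equation}

Let $\mathscr P$ be a finite set of primes $p\equiv7\bmod12$ for which $L=\sum_{p\in\mathscr P}1/p$ is large, and let $\ell$ be their product. Write $\omega(m)$ for the number of $p\in\mathscr P$ that divide $m$. Put $\eta(m)=1$ if $\omega(m)\ge2L$, and $\eta(m)=0$ otherwise. Then $\eta$ has period $\ell$. We shall show that, when $N$ is large in terms of $K$ and $\mathscr P$,
\begin{equation}\label{63}
\sum_m(1-\eta(m))a_3(m)^2\ll\frac{P^2}L,\qquad\sum_m\eta(n-m)|\widehat G(m)|^2\ll\frac{Z^2}L,
\end{equation}
with constants independent of $\mathscr P$ and $n$. Granted this, split \eqref{61} according to the value of $\eta(m)$ and apply Cauchy's inequality to each part. By \eqref{62} and \eqref{63}, the sum is $O(PZL^{-1/2})$. As $L$ may be taken arbitrarily large, the lemma follows.

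To prove \eqref{63}, note that for every integer $c$ the random variable $\omega(c-\xi_k^\pm)$ is a sum of independent indicator variables, by the Chinese remainder theorem. Its variance is therefore at most its mean. For $p\in\mathscr P$, the congruence $x^3\pm y^3\equiv0\bmod p$ has $3p-2$ solutions, so $\omega(\xi_3^\pm)$ has mean $3L+O(1)$. Chebyshev's inequality gives $\PP(\omega(\xi_3^\pm)<2L)\ll1/L$, and Lemma \ref{L23} yields the first bound in \eqref{63}.

For the second bound we apply Lemma \ref{L52} to $m\mapsto\eta(n-m)$. Only $\ell$ different functions occur, so the error term is uniform in $n$. It remains to show that
\begin{equation}\label{64}
\sum_h|\widehat{\Psi^\pm}(h)|^2\,\PP\big(\omega(n-h-\xi_6^\pm)\ge2L\big)\ll1/L .
\end{equation}
When $p\nmid c$, the congruence $x^6\pm y^6\equiv c\bmod p$ has $p+O(p^{1/2})$ solutions, by the classical evaluation in terms of Jacobi sums.

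Consider the upper sign. Since $p\equiv3\bmod4$, the congruence $x^6+y^6\equiv0\bmod p$ has only the trivial solution. Hence $\omega(c-\xi_6^+)$ has mean at most $L+O(1)$ for \emph{every} integer $c$. By Chebyshev's inequality, each probability in \eqref{64} is $O(1/L)$. As $\|\Psi^+\|_2\ll1$, this proves \eqref{64} in this case.

For the lower sign, the congruence $x^6\equiv y^6\bmod p$ has fewer than $6p$ solutions. The mean of $\omega(-h-\xi_6^-)$ is thus at most $L+6\kappa(h)+O(1)$, where
$$ \kappa(h)=\sum_{p\in\mathscr P,\ p\mid h}\frac1p . $$
If $\kappa(h)\le L/12$, then Chebyshev's inequality again shows that the probability is $O(1/L)$. By Lemma \ref{L53}, when $N$ is large, the other $h$ contribute at most
$$ \frac{12}L\sum_h\kappa(h)|\widehat{\Psi^-}(h)|^2=\frac{12}L\sum_{p\in\mathscr P}\frac1p\sum_{h\equiv0\bmod p}|\widehat{\Psi^-}(h)|^2\ll\frac1L\sum_pp^{-7/4}\ll\frac1L . $$
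This establishes \eqref{64}, and with it the lemma.
\end{proof}

\section{D\'enouement}

In this section the constants in $O$-terms are absolute unless indicated otherwise, while the rate of decay in $o$-terms may depend on $K$. On the support of $\chi$, we have $\Theta\ll_KN^{1/4}$ by \eqref{41}. Since $f_2=\frac12(\Theta-1)$, it follows that
\begin{equation}\label{71}
\chi f_2^2=\tfrac14N^{1/2}\Psi^++O_K(N^{1/4}),\qquad
\chi|f_2|^2=\tfrac14N^{1/2}(\mu_N+\Psi^-)+O_K(N^{1/4}).
\end{equation}
By \eqref{25}, these error terms contribute $O_K(N^{3/4})$ when integrated against $|f_3f_6|^2$.

\begin{proof}[The proof of Theorem \ref{thmA}]
Take $N=n$ and insert $1=(1-\chi)+\chi$ in \eqref{13}. By \eqref{51} and Lemmas \ref{L31} and \ref{L42},
$$ \int_0^1(1-\chi)f^2e(-\alpha n)\dd\alpha=\gamma^2\grS(n)n\exp(-2\pi)+O\big(n(\log K)^{-1/3}\big)+o(n). $$
By \eqref{71} and Lemma \ref{L61},
$$ \int_0^1\chi f^2e(-\alpha n)\dd\alpha=\tfrac14N^{1/2}\int_0^1\Psi^+F_3^+F_6^+e(-\alpha n)\dd\alpha+o(n)=o(n). $$
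Consequently
$$ \limsup_{n\to\infty}\Big|\frac{R(n)}n-\gamma^2\grS(n)\Big|\ll(\log K)^{-1/3}. $$
The left hand side does not depend on $K$, so it is zero. The final assertion of the theorem follows because $\grS(n)\gg1$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thmB}]
By Parseval's identity,
$$ \sum_{n=1}^\infty r(n)^2\exp(-4\pi n/N)=\int_0^1|f|^2\dd\alpha. $$
As before, \eqref{51} and Lemmas \ref{L31} and \ref{L42} give
\begin{equation}\label{72}
\int_0^1(1-\chi)|f|^2\dd\alpha=\gamma^2\grS^*\frac N{4\pi}+O\big(N(\log K)^{-1/3}\big)+o(N),
\end{equation}
while \eqref{71} gives
$$ \int_0^1\chi|f|^2\dd\alpha=\tfrac14N^{1/2}\int_0^1(\mu_N+\Psi^-)(\sigma_3+F_3^-)(\sigma_6+F_6^-)\dd\alpha+o(N). $$
We multiply out. Each of $\Psi^-$, $F_3^-$ and $F_6^-$ has mean zero. The divisor bound $a_3^-(m)\ll|m|^\eps$ shows that $\int F_3^-F_6^-\dd\alpha\ll Z^{2+\eps}$. Lemma \ref{L51}, applied to $\Phi^-$, shows that
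$$ \sigma_6\int_0^1\Psi^-F_3^-\dd\alpha\ll_KZP^2N^{-3/8},\qquad\sigma_3\int_0^1\Psi^-F_6^-\dd\alpha\ll_KPZ^2N^{-3/8}. $$
All three bounds are $o(N^{1/2})$, and Lemma \ref{L61} gives the same for the triple product. Hence
$$ \int_0^1\chi|f|^2\dd\alpha=\tfrac14N^{1/2}\mu_N\sigma_3\sigma_6+o(N). $$

It remains to evaluate $\mu_N$. A dyadic dissection based on \eqref{43} shows that $\int_{\grM(Q)}|f_2|^2\dd\alpha\ll Q$. By \eqref{71} and \eqref{51}, therefore,
$$ \tfrac14N^{1/2}\mu_N=\int_0^1\chi|f_2|^2\dd\alpha+o(N^{1/2})=\sigma_2+O(N^{1/2}/K)+o(N^{1/2}). $$
Also $\sigma_2\sigma_3\sigma_6\sim\gamma N/(4\pi)$. We add \eqref{72}, let $N\to\infty$, and then let $K\to\infty$. This yields
$$ \sum_{n=1}^\infty r(n)^2\exp(-4\pi n/N)\sim(\gamma+\gamma^2\grS^*)\frac N{4\pi}. $$
The Hardy--Littlewood Tauberian theorem states that if $c_n\ge0$ and $\sum c_n\exp(-sn)\sim C/s$ as $s\to0^+$, then $\sum_{n\le X}c_n\sim CX$. This proves the asymptotic formula in Theorem \ref{thmB}. Applied to $f(0)\sim\gamma N/(2\pi)$, it also gives $\sum_{n\le X}r(n)\sim\gamma X$. Finally, by Cauchy's inequality,
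$$ \#\{n\le X:r(n)\ge1\}\ge\Big(\sum_{n\le X}r(n)\Big)^2\Big(\sum_{n\le X}r(n)^2\Big)^{-1}\sim\frac{\gamma X}{1+\gamma\grS^*}. \qedhere $$
\end{proof}

\end{document}
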